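\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\oo}{\mathfrak{o}}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tA}{\tilde A}
\newcommand{\sym}[1]{\left(\frac{y}{#1}\right)}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\trace}{trace}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title{Orbital Integrals and Quadratic $L$-functions of Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

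\begin{document}

\begin{abstract}
We evaluate the regular semisimple orbital integrals of the unit
function on symplectic and orthogonal Lie algebras of every rank, over
every nonarchimedean local field of odd residue characteristic. A
conjugacy class determines an order $\oo[y]/(f)$. We extend the Jacobi
symbol of $y$ to all ideals of this order. The resulting Dirichlet
series has a functional equation, and its normalized value at $s=0$ is
the stable orbital integral. Each individual orbital integral is a
signed sum of products of two such values.

Over a field of Laurent series this identifies the virtual motives that
control these integrals: they come from double covers of strata in the
Hilbert schemes of a plane curve. The argument is local and elementary.
It does not use the fundamental lemma, and it gives a new proof of that
lemma for these Lie algebras.
\end{abstract}
\maketitle

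\setcounter{section}{-1}
\section{Introduction}

\subsection{The motives behind orbital integrals}

Let $\lie$ be a symplectic or orthogonal Lie algebra over the ring of
integers $\oo$ of a local field. The orbital integrals of the
characteristic function of $\lie(\oo)$ are the local terms of the trace
formula at almost every place. Gordon and Hales \cite{GH} described the
transfer factor on $\lie$ by a first order formula. They saw this as
the beginning of a program whose goal is to find the virtual motives
that control orbital integrals.

Such motives are now known to exist \cite{CuH,CHL}. The fundamental
lemma is a theorem \cite{N,W2}, and it has been lifted to an identity
of motives \cite{FLW}. These results compare orbital integrals without
evaluating them. An evaluation cannot be a polynomial in the order $q$
of the residue field, because elliptic and hyperelliptic curves occur
\cite{KL,H}.

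This article gives an evaluation. Suppose that the nonzero eigenvalues
of $X\in\lie$ are the roots of $f(x^2)$. The Jacobi symbol $\sym I$ is
classically defined for ideals $I\subset\oo[y]$ that are prime to $y$.
We extend it to all ideals of finite index and form the series
$$\sum_{I\ni f}\sym I\,[\oo[y]:I]^{-s}.$$
After division by a quadratic $L$-factor, this is a polynomial in
$q^{-s}$ with a functional equation under $s\mapsto1-s$. Its value at
$s=0$ is the stable orbital integral of $X$, for both
$\mathfrak{sp}(2n)$ and $\mathfrak{so}(2n+1)$. A variant of the symbol
serves for $\mathfrak{so}(2n)$. The precise statement is Theorem
\ref{main}.

\subsection{Earlier work}

In rank one our series is a local factor of Zagier's $L$-function
\cite{Z}, on which Altu\u g's work on Beyond Endoscopy rests
\cite{Al}. Yun \cite{Y2} expressed the orbital integrals of
$\mathfrak{gl}(n)$ as values of zeta functions of orders, and Arthur
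\cite{A} pointed out the significance of this for the trace formula.
Cai and Cui \cite{CC} ask whether such a formula exists for other
groups, and obtain it for unramified unitary groups. Kivinen and Tsai
\cite{KT} give combinatorial formulas for tame elements of
$\mathfrak{gl}(n)$. For the Lie algebras treated here there are
formulas for special elements and germs \cite{H,CuH}, a recursive
algorithm in large residue characteristic \cite{T}, and lower bounds
\cite{CKL}. We know of no earlier formula that covers all elements.

\subsection{The method}

We first count self-dual lattices that contain a given vector (Theorem
\ref{lag}). The result is an analogue of the Jacquet-Rallis fundamental
lemma \cite{Y1}. The idea of proving such an identity by induction on
the rank, using the Fourier transform and an uncertainty principle, is
due to Beuzart-Plessis \cite{BP}. The idea of recovering endoscopic
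orbital integrals by letting the vector tend to zero is due to Xiao
\cite{X}. With \cite{KV}, these papers give a local proof of the
fundamental lemma for unitary groups. The new ingredients here are the
extended symbol, a self-dual function on an arbitrary finite
$\oo$-module (Lemma \ref{selfdual}), and a doubling argument that
closes the induction in the symplectic case.

Mao and Wan \cite{MW} have recently proved a fundamental lemma for the
orthogonal Gan-Gross-Prasad model. It also compares self-dual quadratic
lattices with a weighted count of lattices on the general linear side.
The second half of Theorem \ref{lag} is an identity of the same kind.
We have not compared the weights, but we expect it to be equivalent to
a form of theirs, and we claim no priority for it. We prove it from
scratch because the explicit weights are what we need.

\subsection{Notation}

Throughout, $F$ is a nonarchimedean local field of any characteristic,
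with ring of integers $\oo$, uniformizer $\varpi$, valuation $v$, and
residue field $k$ of odd order $q$. Let $\chi$ be the quadratic
character of $k^\times$, extended to $F^\times$ by $\chi(\varpi)=1$.
Put $\eps=\chi(-1)$. Fix a character $\psi$ of $F$ that is trivial on
$\oo$ but not on $\varpi^{-1}\oo$, and put
$$\gamma=q^{-1/2}\sum_{a\in k^\times}\chi(a)\psi(a/\varpi).$$
Thus $\gamma^2=\eps$. For an integer $m$, let $\gamma_m$ be $1$ if $m$
is even and $\gamma$ if $m$ is odd.

\section{Quadratic $L$-functions of orders}

\subsection{Orientations}

By a \emph{module} we mean a finite $\oo$-module, unless the context
says otherwise. Write $|N|$ for the order of $N$ and $\ell(N)$ for its
length, and put $N^*=\Hom(N,F/\oo)$. For $t\in N$ put
$\ell(t)=\ell(\oo t)$ and $N/t=N/\oo t$.

A \emph{frame} of $N$ is a sequence $(e_1,\dots,e_\ell)$ such that the
submodules $\oo e_1+\dots+\oo e_i$ form a composition series. The
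determinant of a vector space extends to modules \cite{St}: there is a
line $\det N$ over $k$, in which each frame defines a nonzero vector.

\begin{defn} (orientation)
An \emph{orientation} of $N$ is a nonzero vector of $\det N$ modulo
$k^{\times2}$. Each module has two orientations, written $\pm o$. An
orientation of the zero module is a sign.
\end{defn}

We use the following rules freely.
\begin{itemize}
\item Orientations $o'$ of a submodule and $o''$ of the quotient
determine an orientation $o'\cdot o''$, by concatenation of frames. The
product is associative. On a direct sum with summands of lengths
$\ell',\ell''$ we have the \emph{sign rule}
$o'\cdot o''=\eps^{\ell'\ell''}o''\cdot o'$.
\item The frame $(\varpi^{\ell(t)-1}t,\dots,\varpi t,t)$ gives an
orientation $[t]$ of $\oo t$, and $[ut]=\chi(u)^{\ell(t)}[t]$ for units
$u$. We use the same symbol for the image of $t$ in a quotient; its
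place in a product shows which quotient is meant.
\item A frame has a dual frame $(e_\ell^*,\dots,e_1^*)$, with
$e_i^*(e_i)=\varpi^{-1}$ and $e_i^*(e_j)=0$ for $j<i$. This gives an
orientation $o^*$ of $N^*$, and $(o'\cdot o'')^*=o''^*\cdot o'^*$. If
$\xi(t)=\varpi^{-\ell(t)}$, then $[t]^*=[\xi]$ on $(\oo t)^*$.
\end{itemize}

\subsection{Even modules}

A module is \emph{even}, of type $2\mu$, if it is a direct sum
$\bigoplus\oo e_i$ with $\ell(e_i)=2\mu_i$ and
$\mu_1\ge\mu_2\ge\cdots$. Its \emph{standard} orientation is
$\prod[e_i]$. This does not depend on the $e_i$, because an
automorphism has the same determinant on $\varpi^{2j}N/\varpi^{2j+1}N$
as on $\varpi^{2j+1}N/\varpi^{2j+2}N$.

\begin{defn}
Let $N$ be oriented. Put $\theta(N)=0$ if $N$ is not even, and
$$\theta(N)=\pm\bigl|\textstyle\bigwedge^2N\bigr|^{1/2}
=\pm q^{\sum(i-1)\mu_i}$$
if $N$ has type $2\mu$. The sign is $+$ when the orientation is
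standard. For $t\in N$, orient $N/t$ by $o_N=[t]\cdot o_{N/t}$, and put
$$\rho_N(t)=q^{-\ell(t)/2}\,\theta(N/t).$$
\end{defn}

Clearly $\theta(N^*)=\theta(N)$. We have $\theta(N)=0$ unless
$N/\varpi^2N$ is free over $\oo/\varpi^2$. If it is free of rank $n$,
and carries its standard orientation, then
\begin{equation}\label{peel}
\theta(N)=q^{\binom n2}\theta(\varpi^2N).
\end{equation}
If $Z$ is cyclic and $\ell(Z)\ge\ell(B)$, then
\begin{equation}\label{long}
\theta(Z\oplus B)=|B|^{1/2}\theta(Z)\theta(B).
\end{equation}

\subsection{Quadratic symbols}\label{symbols}

Let $I\subset\oo[y]$ be an ideal of finite index. Put $N=\oo[y]/I$, and
let $K$ be the kernel of $y$ on $N$. Then $N/yN=\oo/\varpi^j$, where
$j=\ell(K)$. An orientation $o'$ of $N/K$ is carried by $y$ to an
orientation $yo'$ of $yN$. We orient $K$ by the equation
\begin{equation}\label{oK}
o_K\cdot o'=\eps^{j(\ell(N)-j)}\;yo'\cdot[1]
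\end{equation}
between orientations of $N$. Multiplication by $y$ and evaluation at
$0$ give an exact sequence
$$0\to K\to I/yI\to\varpi^j\oo\to0.$$
For $f\in I$ with $f(0)\ne0$, the module $I/(yI+\oo f)$ is thus an
extension of $\varpi^j\oo/f(0)\oo$ by $K$. We orient it by
$o_K\cdot[\varpi^j]$.

\begin{defn} (the symbols)
Put
$$\sym I=|K|^{1/2}\theta(K),\qquad
\sym I_f=\theta\bigl(I/(yI+\oo f)\bigr).$$
\end{defn}

Both symbols are integers. The second vanishes unless $v(f(0))$ is
even. If $y$ is invertible on $N$, the first is the Jacobi symbol
$\chi(\det(y|N))$.

\begin{ex}
Let $I=(\varpi^m,y-y_0)$ with $y_0\ne0$, so that $j=\min(m,v(y_0))$.
Then $\sym I$ is $q^{j/2}\chi(y_0)^{m-j}$ for even $j$, and $0$ for odd
$j$. These are the coefficients of Zagier's $L$-function.
\end{ex}

\subsection{The $L$-functions}

Let $f\in\oo[y]$ be monic and separable of degree $n$, with
$f(0)\ne0$. Put
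$$d=v(f(0)),\quad R=\oo[y]/(f),\quad A=F[y]/(f),\quad
\tA=A[x]/(x^2-y).$$
Let $\oo_A$ be the maximal order of $A$. Let $\eta$ be the character of
$A^\times$ given by the product, over the field factors of $A$, of the
Hilbert symbols $(\,\cdot\,,y)$. Write $L(s,\eta)$ for its $L$-factor
and $q^{a(\eta)}$ for the norm of its conductor.

\begin{defn}
Summing over ideals of finite index, put
$$\cL^C_f(s)=\sum_{I\ni f}\sym I[\oo[y]:I]^{-s},\qquad
\cL^D_f(s)=\sum_{I\ni f}\sym I_f[\oo[y]:I]^{-s}.$$
Define power series $\cP_f^C$ and $\cP_f^D$ by
$\cL_f(s)=L(s,\eta)\,\cP_f(q^{-s})$. Put
$$\delta^C=\ell(\oo_A/R)+\tfrac12(d-a(\eta)),\qquad
\delta^D=\ell(\oo_A/R)-\tfrac12a(\eta).$$
\end{defn}

If $d$ is odd, then $\cP_f^D=0$. If $f=1$, both series are $1$.

\subsection{Lie algebras considered}

Let $G$ be $Sp(2n)$, $SO(2n+1)$ or $SO(2n)$, defined over $\oo$ by a
self-dual lattice. We call these types $C$, $B$ and $D$. In type $D$
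the group need not be split. Let $X\in\lie(F)$ have characteristic
polynomial $f(x^2)$, or $xf(x^2)$ in type $B$. This covers every
regular semisimple element with a nonzero orbital integral, except
those of type $D$ with eigenvalue $0$. Those are reached by local
constancy.

Let $\orb(X)$ be the orbital integral of the characteristic function of
$\lie(\oo)$. We give volume $1$ to $G(\oo)$ and to the parahoric
subgroup of the centralizer $T$ of $X$. Equivalently, the maximal
compact subgroup of $T$ has volume $2^r$, where $r$ is the number of
factors of $A$ on which $\eta$ is ramified.

A factorization $f=f_1f_2$ into monic polynomials determines an element
of an endoscopic Lie algebra. In type $C$, the polynomial $f_2$ belongs
to its orthogonal factor. The transfer factor has a sign, recalled in
Section \ref{orbits}. Put $d_i=v(f_i(0))$ and
$$\orb(f_1,f_2)=\sum_{X'}\sign(X')\,\orb(X'),$$
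summed over the conjugacy classes in the stable class of $X$. The stable
orbital integral is $\orb(f,1)$.

\subsection{The Main Theorem}

\begin{thm}\label{main}
Let $F$ have odd residue characteristic, and let $f$ be as above.
\begin{enumerate}
\item The series $\cP_f^C$, and for even $d$ the series $\cP_f^D$, are
polynomials in $\mathbb Z[t]$ with constant term $1$. With
$\delta=\delta^C$ or $\delta^D$ respectively, they have degree
$2\delta$ and satisfy
$$\cP_f(t)=(qt^2)^{\delta}\,\cP_f\bigl(1/(qt)\bigr).$$
\item The stable orbital integral of $X$ is $\cP^C_f(1)$ in types $B$
and $C$, and $\cP_f^D(1)$ in type $D$.
\item For every factorization $f=f_1f_2$, with resultant
$\res(f_1,f_2)$,
$$\orb(f_1,f_2)=|\res(f_1,f_2)|^{-1}\times
\begin{cases}
\cP^C_{f_1}(1)\,\cP^C_{f_2}(1)&\text{in type }B,\\
q^{d_2/2}\,\cP^C_{f_1}(1)\,\cP^D_{f_2}(1)&\text{in type }C,\\
\cP^D_{f_1}(1)\,\cP^D_{f_2}(1)&\text{in type }D.
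\end{cases}$$
\end{enumerate}
\end{thm}

The proof occupies Sections \ref{padic} to \ref{proof}. The functions
$\sign$ run through all the characters of a finite group that
parametrizes the classes in the stable class. So (3) determines each
$\orb(X)$ by finite Fourier inversion.

\begin{rem}
The powers of $q$ in (3) are the discriminant factors of the transfer
factor. Hence (2) and (3) contain the fundamental lemma for these Lie
algebras, and (2) contains the nonstandard fundamental lemma relating
types $B$ and $C$. These two consequences are known in large residue
characteristic \cite{N,W2}. What we add to them is a local proof.
\end{rem}

\begin{rem}
Suppose that $f$ is defined over a global field, and omit a finite set
of places that contains the archimedean ones, those above $2$, and
those where $f$ is not integral. The product of the remaining series
$\cL_f^C$ is a quadratic Hecke $L$-function times finitely many
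polynomials $\cP_f^C$. It therefore has a continuation and a functional
equation. The symbol $\sym I$ does not involve $f$, so each Dirichlet
coefficient is a periodic function of $f$. These are the properties of
Zagier's function that are used in \cite{Al}.
\end{rem}

\subsection{Motivic interpretation}

Let $F=k((\varpi))$. The ideals $I\ni f$ of colength $m$ are the
$k$-points of a Hilbert scheme of the plane curve $f=0$. Let
$H_{m,\mu}$ be the reduced locally closed subscheme on which $K$ has
type $2\mu$. On $H_{m,\mu}$, the standard frames identify $\det K$ with
the square of a line bundle, and the isomorphism of determinants behind
(\ref{oK}) trivializes $\det K$. The square roots of this
trivialization form an \'etale double cover $H'_{m,\mu}\to H_{m,\mu}$.
Define a virtual motive
$$M_m=\sum_\mu\mathbb L^{\sum i\mu_i}
\bigl([H'_{m,\mu}]-[H_{m,\mu}]\bigr),$$
where $\mathbb L$ is the Lefschetz motive.

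\begin{cor}
Put $\delta=\delta^C$, and define $p_m$ by
$$\sum_m p_mq^{-ms}=L(s,\eta)^{-1}\sum_m
\trace(\operatorname{Frob},M_m)\,q^{-ms}.$$
The stable orbital integral in types $B$ and $C$ is
$p_\delta+\sum_{m<\delta}(1+q^{\delta-m})p_m$. In particular, it is
controlled by $M_0,\dots,M_\delta$ together with Artin and Tate
motives.
\end{cor}

\begin{proof}
A point of $H_{m,\mu}(k)$ has two rational lifts if $o_K$ is standard,
and none otherwise. So the trace on $M_m$ is the coefficient of
$q^{-ms}$ in $\cL^C_f$. Apply (1) and (2) of Theorem \ref{main}.
\end{proof}

The same holds in type $D$, with $I/(yI+\oo f)$ in place of $K$, the
exponent $\sum(i-1)\mu_i$, and $\delta=\delta^D$.

\section{$p$-adic theory}\label{padic}

\subsection{Orbits and the function $\sign$}\label{orbits}

Let $\lambda:A\to F$ be the coefficient of $y^{n-1}$. The order $R$ is
self-dual for the pairing $\lambda(ab)$, and $\lambda(1/y)=-1/f(0)$. We
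give $R$ volume $1$, and we write $|a|$ for the absolute value of the
norm of $a\in A$. Thus $|y|=q^{-d}$, and $\eta(y)=\eta(-1)=\eps^d$.

More generally, let $P\in\oo[x]$ be monic and either even or odd. Let
$\lambda_P$ be the top coefficient on $F[x]/(P)$, and let
$w\mapsto\bar w$ be the involution $x\mapsto-x$. An invertible element
$Q$ with $\bar Q=\pm Q$ defines a bilinear form
$$\langle w,w'\rangle_Q=\lambda_P(Q\bar ww'),$$
for which $x$ is skew-adjoint. Put $\Nm w=w\bar w$. For $c\in A^\times$
define a space $V_c$ as follows.
\begin{itemize}
\item Type $C$: $P=f(x^2)$ and $Q=c$. Here
$\langle w,xw\rangle=\lambda(c\Nm w)$.
\item Type $D$: $P=f(x^2)$ and $Q=cx$. Here
$\langle w,w\rangle=\lambda(c\Nm w)$.
\item Type $B$: $P=xf(x^2)$, so that $F[x]/(P)=\tA\times F$, and
$Q=(c,1)$. The quadratic form is $\lambda(cy^{-1}\Nm w)+z^2/f(0)$, of
determinant $1$ modulo squares.
\end{itemize}

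Let $\cX_c$ be the set of $x$-stable self-dual lattices in $V_c$. The
torus $T$ is the kernel of $\Nm$ on $\tA^\times$, and it has finitely
many orbits on $\cX_c$. The classes in the stable class of $X$
correspond to those $c\in A^\times/\Nm\tA^\times$ for which $V_c$
contains a self-dual lattice \cite[I.7]{W1}. Since $G(F)$ is transitive
on self-dual lattices, the orbital integral attached to $c$ is
$$\orb_c=\sum_{\Lambda\in T\backslash\cX_c}\vol(T_\Lambda)^{-1}.$$
For the other $c$ this sum is empty.

A factorization $f=f_1f_2$ gives $A=A_1\times A_2$ and
$\eta=\eta_1\eta_2$. We have $\lambda_P(w)=\trace(w/P'(x))$.
Waldspurger's formula \cite[X.8]{W1}, in the form given in
\cite[2.2]{GH}, therefore says that $\sign$ is the value of $\eta_2$ at
$P'(x)^2/Q$ in types $B$ and $C$, and at $P'(x)^2/(xQ)$ in type $D$.
This value is $\eta_2(c)$, up to a factor $\eps^{d_2}$ in type $C$.
That factor is harmless, since for odd $d_2$ we shall show that the sum
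is zero. So we take
$$\orb(f_1,f_2)=\sum_c\eta_2(c)\,\orb_c.$$

\subsection{Lagrangian ideals}

Let $P,Q\in\oo[x]$ each be even or odd. An ideal $J$ of $\oo[x]/(P,Q)$
is \emph{Lagrangian} if its annihilator is $\bar J$.

\begin{lem}\label{dictionary}
Let $P$ be monic and put $S=\oo[x]/(P)$. Consider the $x$-stable
lattices $\Lambda$ that contain $1$ and are self-dual for
$\langle\ ,\ \rangle_Q$. There are none unless $Q\in S$. In that case
$\Lambda\mapsto Q\Lambda/QS$ is a bijection onto the Lagrangian ideals
of $S/QS$.
\end{lem}

\begin{proof}
The order $S$ is self-dual for $\lambda_P(ww')$. So the dual of an
$S$-lattice $\Lambda$ is $\Lambda^\perp=\{w:Q\bar\Lambda w\subset S\}$.
If $1\in\Lambda=\Lambda^\perp$, then $S\subset\Lambda\subset Q^{-1}S$.
For any $\Lambda$ in this range, with $J=Q\Lambda$, we have
$Q\Lambda^\perp=\{w:\bar Jw\subset QS\}$.
\end{proof}

Let $f,g\in\oo[y]$ be coprime over $F$, one of them monic. Let
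$\Phi^C(f,g)$ be the number of Lagrangian ideals of
$\oo[x]/(f(x^2),g(x^2))$. If $f(0)\ne0$, let $\Phi^D(f,g)$ be the number
of Lagrangian ideals of $\oo[x]/(f(x^2),xg(x^2))$. Put
$$\Psi^C(f,g)=\sum_{I\ni f,g}\sym I,\qquad
\Psi^D(f,g)=\sum_{I\ni f,g}\sym I_f.$$

\begin{thm}\label{lag}
We have $\Phi^C=\Psi^C$ and $\Phi^D=\Psi^D$.
\end{thm}

This is proved in Section \ref{lagproof}.

\subsection{Lattices in $A$}

In the rest of the paper a lattice in $A$ is understood to be stable
under $R$. There are finitely many modulo $A^\times$. Hence the number
of ideals of $R$ of colength at most $m$ grows polynomially in $m$. The
same is true of any order in an \'etale algebra.

For a lattice $L$, let $L^\vee$ be its dual under $\lambda(ab)$, and
put $C_L=L/yL$. This module has length $d$, and the pairing
$\lambda(ab/y)$ identifies $C_L^*$ with $C_{L^\vee}$. If
$A=A_1\times A_2$, let $L_1$ be the image of $L$ in $A_1$, and put
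$L_2=L\cap A_2$. Then $C_L$ is an extension of $C_{L_1}$ by $C_{L_2}$.

\begin{lem}\label{lattices}
There is a unique family of orientations $o_L$ of the $C_L$ such that
$o_R=[1]$ and, for $L'\subset L$ and any orientation $o$ of $L/L'$,
\begin{equation}\label{transport}
yo\cdot o_L=\eps^{d\,\ell(L/L')}\,o_{L'}\cdot o
\qquad\text{on }L/yL'.
\end{equation}
It has the following properties.
\begin{enumerate}
\item[(a)] Multiplication by $t\in A^\times$ carries $o_L$ to
$\eta(t)\,o_{tL}$.
\item[(b)] $o_L^*=\chi(-f(0))^d\,o_{L^\vee}$.
\item[(c)] If $L=I/(f)\subset R$, then
$o_L=\eps^{jd}\,o_K\cdot[\varpi^j]$, in the notation of Section
\ref{symbols}.
\item[(d)] $o_L=\pm\,o_{L_2}\cdot o_{L_1}$, with a sign independent of
$L$.
\end{enumerate}
\end{lem}

\begin{proof}
Relation (\ref{transport}) is transitive along chains, and any two
lattices contain a third. So a family that satisfies it exists and is
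determined by any one member.

The relation is preserved by multiplication by $t$. Its dual is the
relation for $L^\vee\subset L'^\vee$. It also holds for the family
$o_{L_2}\cdot o_{L_1}$. Indeed, put $\ell_i=\ell(L_i/L_i')$. The
relations for $A_1$ and $A_2$ supply the sign
$\eps^{d_1\ell_1+d_2\ell_2}$, and the sign rule, used once on each
side, supplies $\eps^{d_2\ell_1+d_1\ell_2}$. Hence (a), (b) and (d)
hold up to signs independent of $L$. This proves (d), and (b) follows
on taking $L=R$.

For (a), we may assume by (d) that $A$ is a field and $L=\oo_A$. Let
$\chi_A$ be the quadratic character of its residue field $k_A$, and
write $y=\pi^mu$ with $\pi$ a uniformizer and $u$ a unit. A unit $t$
acts on $o_L$ by $\chi_A(t)^m=\eta(t)$. For $t=\pi$, choose an
orientation $o$ of $k_A$, and suppose after a change of sign that
$o_L=\pi^{m-1}o\cdots\pi o\cdot o$. Then
$yo\cdot o_L=\chi_A(u)\,\pi o_L\cdot o$. By (\ref{transport}), $\pi$
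acts by $\chi_A(u)\chi_A(-1)^m=\eta(\pi)$.

For (c), put $\ell=\ell(R/L)$ and apply (\ref{transport}) to
$L\subset R$, with $o=o_K\cdot o'$. The left side is
$yo_K\cdot yo'\cdot[\varpi^j]\cdot[1]$. The two middle factors orient
the summands of $(L+yR)/(L\cap yR)$, and exchanging them costs
$\eps^{(\ell-j)(d-j)}$. By (\ref{oK}), the left side becomes
$\eps^{(\ell-j)d}(o_K\cdot[\varpi^j])\cdot o$. Now compare with the
right side.
\end{proof}

Part (a) is the familiar description of the tame symbol as a commutator
\cite{ADK}. Write $\rho_L$ for $\rho_{C_L}$, regarded as a function on
$A$ supported on $L$. By (a),
\begin{equation}\label{equiv}
\theta(C_{tL})=\eta(t)\theta(C_L),\qquad
\rho_{tL}(tu)=\eta(t)\rho_L(u).
\end{equation}

For $u^*\in L^\vee$, let $K_L(u^*)\subset C_L$ be the kernel of $u^*$.
It is dual to $C_{L^\vee}/u^*$, and we give it the dual orientation. If
$L=I/(f)$, then $K_L(1)=K$, and the functional $1$ takes the generator
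$\varpi^j$ of $C_L/K$ to $-\varpi^j/f(0)$. So (b) and (c) give
\begin{equation}\label{twoK}
o_K=\bigl(\eps^{d+1}\chi(f(0))\bigr)^j\,o_{K_L(1)}.
\end{equation}
The symbol $\sym I$ vanishes for odd $j$, and $\sym I_f$ vanishes for
odd $d$. We conclude that
\begin{equation}\label{weights}
\sym I=q^{d/2}\rho_{L^\vee}(1),\qquad\sym I_f=\theta(C_L).
\end{equation}

\begin{ex}
Let $n$ be even and $f=\varpi^nf_0(y/\varpi)$, where $yf_0(y)$ is
separable modulo $\varpi$. If $f_0(c)$ is a unit, then (\ref{equiv})
and (\ref{weights}) show that $I=(f,y-c\varpi)$ has
$\sym I_f=\chi(f_0(0)f_0(c))$. Summing over $c$ shows how hyperelliptic
curves enter the formula.
\end{ex}

\section{Some lemmas}

\subsection{A self-dual function}

\begin{lem}\label{selfdual}
For every oriented module $N$ and every $\xi\in N^*$,
$$|N|^{-1/2}\sum_{t\in N}\rho_N(t)\psi(\xi(t))
=\gamma_{\ell(N)}\,\rho_{N^*}(\xi).$$
\end{lem}

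\begin{proof}
Take $N=N_\tau=\bigoplus\oo e_i$ with $\ell(e_i)=\tau_i$, oriented by
$\prod[e_i]$. Identify $N$ with $N^*$ by the pairing
$\sum t_i\xi_i\varpi^{-\tau_i}$. If $r$ of the $\tau_i$ are odd, then
$o^*=\eps^{\binom r2}o$ and $\gamma^r=\eps^{\binom r2}\gamma_r$. So we
must show that $\rho_\tau=\rho_{N_\tau}$ is an eigenfunction of the
unitary Fourier transform, with eigenvalue $\gamma^r$. We prove this
together with the same assertion for
$\rho'_\tau(t)=\rho_\tau(\varpi t)$, by induction on $\ell(N)$. The
case $N=0$ is trivial.

Suppose that $\tau=(1,\tau')$, and write $t=(t_1,t')$. If $t_1=0$, then
$N/t$ has a summand $k$, so $\rho_\tau(t)=0$. In particular
$\rho_\tau'=0$. If $t_1\ne0$, then $N/t\cong N_{\tau'}/\varpi t'$ and
$\ell(t)=\ell(\varpi t')+1$. The sign rule gives
$$\rho_\tau(t)=\eps^{\ell(N_{\tau'})}q^{-1/2}\chi(t_1)\,
\rho'_{\tau'}(t').$$
Since $\chi$ has eigenvalue $\gamma$, this case follows by induction.

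Now suppose that there are $n$ parts, all at least $2$. Put
$\sigma_i=\tau_i-2$, and let $\pi:N\to N_\sigma$ be reduction. Define
three functions on $N$ by
$$F_0(t)=\rho_\sigma(\pi t),\qquad F_1(\varpi t)=\rho'_\sigma(\pi t),
\qquad F_2(\varpi^2t)=\rho_\sigma(\pi t),$$
where $F_i$ vanishes outside $\varpi^iN$. Note that $F_1$ is the
restriction of $F_0$ to $\varpi N$. We apply (\ref{peel}) to $N/t$. Its
reduction modulo $\varpi^2$ is free of rank $n$ if $t\in\varpi^2N$,
free of rank $n-1$ if $t\notin\varpi N$, and not free otherwise. In the
second case $\varpi^2(N/t)=\varpi^2N/\varpi^2t$ and
$\ell(t)=\ell(\varpi^2t)+2$. Only pieces of even length have to be
moved, so no signs appear, and we obtain
$$\rho_\tau=q^{\binom n2}\bigl(q^{-n}F_0+F_2-q^{-n}F_1\bigr).$$
It follows that $\rho_\tau'$ is supported on $\varpi N$, with
$\rho'_\tau(\varpi t)=q^{\binom n2}\rho_\sigma(\pi t)$.

The annihilator of $\varpi N$ is the socle of $N$, and the map
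$\varpi t\mapsto\pi t$ identifies $\varpi N$ modulo the socle with
$N_\sigma$, compatibly with the pairings. By induction, $F_1$ and
$\rho'_\tau$ are therefore eigenfunctions with eigenvalue $\gamma^r$.
Also by induction, the Fourier transform takes $q^{-n}F_0$ to
$\gamma^rF_2$ and $F_2$ to $\gamma^rq^{-n}F_0$. The lemma follows.
\end{proof}

With Lemma \ref{lattices}(b), this computes the Fourier transform
$\hat\rho_L(b)=\int_A\rho_L(g)\psi(\lambda(bg))\,dg$. Put
$\gamma_A=\chi(f(0))^d\gamma_d$. Then
\begin{equation}\label{rhohat}
\hat\rho_L(b)=\eps^d\gamma_A\,q^{-d/2}\vol(L)\,\rho_{L^\vee}(yb).
\end{equation}

\subsection{Two sign computations}

\begin{lem}\label{generator}
Let $E$ be an extension of $\varpi^i\oo/\varpi^m\oo$ by $K$, oriented
by $o_K\cdot[\varpi^i]$. Let $e\in E$ map to the class of $s$, and
suppose that $\varpi^re=0$, where $r=m-v(s)\ge0$. Orient $E/e$ by
$o_K\cdot[\varpi^i]$ as well. Then
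$$o_E=\eps^{r\ell(K)}\chi(s)^r\,[e]\cdot o_{E/e}.$$
\end{lem}

\begin{proof}
On $\varpi^i\oo/\varpi^m\oo$ we have
$[\varpi^i]=\chi(s)^r[s]\cdot[\varpi^i]$. Apply the sign rule to
$K\oplus\oo e$.
\end{proof}

Let $C$ be an oriented module of length $d$. For
$v_1,v_2\in C\times F^\times$ and large $M$, put
$E=C\times\varpi^{-M}\oo$. Orient the finite module $E/v_1$ by
$o_C\cdot[\varpi^{-M}]$, and put $\rho_M(v_1,v_2)=\rho_{E/v_1}(v_2)$.

\begin{lem}\label{exchange}
Let $e=v(\beta)\ge0$ and $\nu\equiv M+d\pmod2$. Then
$$\rho_M\bigl((u_1,1),(u_2,\beta)\bigr)
=q^{e/2}\eps^{de+\nu(e+1)}\chi(\beta)^{d+e}\,
\rho_{M+e}\bigl((u_2,1),(u_1,1/\beta)\bigr).$$
\end{lem}

\begin{proof}
Put $v_1=(u_1,1)$, $v_2=(u_2,\beta)$, $v_3=v_2-\beta v_1$ and
$i=\ell(v_3)$. Both $\rho_M(v_1,v_2)$ and $\rho_M(v_2,v_1)$ are
multiples of $\theta$ of the module $E/(\oo v_1+\oo v_2)$. This has
length $M+d-i$, so we may assume that $i\equiv\nu$. The factors in
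front of $\theta$ are $q^{-i/2}$ and $q^{-(i+e)/2}$.

To compare the orientations, divide $E$ by $0\times\varpi^m\oo$, with
$m$ large and even. Lemma \ref{generator} gives
$$[v_1]\cdot o_{E/v_1}=\eps^{de}\chi(\beta)^e\,[v_2]\cdot o_{E/v_2}.$$
Now $\oo v_1+\oo v_2=\oo v_1\oplus\oo v_3$. We have
$[\varpi^iv_2]=\chi(\beta)^{e+i}[\varpi^{i+e}v_1]$. Modulo this cyclic
submodule, $v_2$ and $v_1$ generate complementary summands of lengths
$i$ and $i+e$. Hence
$$[v_2]\cdot[v_1]=\chi(\beta)^{e+i}\eps^{i(i+e)}\,[v_1]\cdot[v_2].$$
Together these give
$\rho_M(v_1,v_2)=q^{e/2}\eps^{de+\nu(e+1)}\chi(\beta)^\nu
\rho_M(v_2,v_1)$. Finally, divide the second coordinate by $\beta$.
This replaces $M$ by $M+e$ and changes the orientation of $E/v_2$ by
$\chi(\beta)^{M+e}$.
\end{proof}

\subsection{Averages over extensions}

The next lemma is in substance a computation of a metaplectic Satake
transform \cite{KP}. We give a direct proof. Since $\Ext^2$ vanishes
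over $\oo$, a uniformly random extension of $C_1$ by $C_2$ induces a
uniformly random extension of any submodule of $C_1$ by any quotient of
$C_2$.

\begin{lem}\label{average}
Let $C_1$ and $C_2$ be oriented. The average of $\theta(C)$ over
$C\in\Ext^1(C_1,C_2)$, oriented by $o_{C_2}\cdot o_{C_1}$, is
$\theta(C_1)\theta(C_2)$.
\end{lem}

\begin{proof}
Fix $m\ge0$. For an oriented module $K$ and $t\in K$, orient
$K_t=(K\oplus\oo)/(t,\varpi^m)$ by $o_K\cdot[1]$. We claim that, as $K$
runs through any finite set of modules,
\begin{equation}\label{cyclic}
\theta(K_t)=\sum_{\xi\in K^*}r(\ell(\xi))\,\rho_{K^*}(\xi)\,
\psi(-\xi(t)),
\end{equation}
with a function $r$ that does not depend on $K$.

Take $M\equiv m\pmod2$ large, and put $E=K\oplus\oo/\varpi^M$. Lemmas
\ref{generator} and \ref{selfdual} give
$$\theta(K_t)=q^{(M-m)/2}\rho_E(t,\varpi^m)
=\frac{\gamma_{\ell(E)}}{q^{m/2}|K|^{1/2}}\sum_{\xi,\beta}
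\rho_{E^*}(\xi,\beta)\,\psi(-\xi(t)-\beta\varpi^m),$$
where $\beta\in\varpi^{-M}\oo/\oo$. The function $\rho_{E^*}$ is
unchanged when $\beta$ is multiplied by an element of $1+\varpi\oo$. So
the terms with $v(\beta)<-m-1$ cancel. For the other terms, the image
$Z$ of $\varpi^{-M}\oo/\oo$ in $E^*/(\xi,\beta)$ is a cyclic submodule
of maximal order. It is therefore a direct summand, and the quotient is
$K^*/\xi$. By (\ref{long}),
$$\rho_{E^*}(\xi,\beta)=q^{-\ell(\xi,\beta)/2}\,\theta(Z)\,
|K|^{1/2}\rho_{K^*}(\xi).$$
The first two factors are computed inside
$\varpi^{-M}\oo/\oo\oplus\oo\xi$, so they depend only on $\beta$ and
$\ell(\xi)$. Moreover $\ell(K)\equiv\ell(\xi)$ when
$\rho_{K^*}(\xi)\ne0$. This proves (\ref{cyclic}).

We now use induction on the number of generators of $C_1$, the case
$C_1=0$ being trivial. Write $C_1=C_1'\oplus\oo/\varpi^m$. A random
extension of $C_1$ by $C_2$ is $K_t$, where $K$ is a random extension
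of $C_1'$ by $C_2$ and $t\in C_2$ is random. Averaging (\ref{cyclic})
over $t$ leaves the terms with $\xi\in C_1'^*$. For such $\xi$, the
module $K^*/\xi$ is dual to a random extension of
$\ker\xi\subset C_1'$ by $C_2$. By induction, the average of
$\rho_{K^*}(\xi)$ is $\rho_{C_1'^*}(\xi)\theta(C_2)$. Sum over $\xi$
and use (\ref{cyclic}) again, with $K=C_1'$ and $t=0$.
\end{proof}

\subsection{An uncertainty principle}

\begin{lem}\label{uncertainty}
Let $H\ge0$ be a bounded function on a nonarchimedean local field. Let
$|a\beta^2|>1$ and $s>0$. If $H(b+\beta)=H(b)$ for all $b$, and
$H(b)=|ab^2|^{-s}H(1/(ab))$ for all $b\ne0$, then $H=0$.
\end{lem}

\begin{proof}
If $|b|\ge|\beta|$, then $H(b)\le|a\beta^2|^{-s}\sup H$. Any other $b$
has $|b+\beta|=|\beta|$, and so obeys the same bound. Hence
$\sup H=0$.
\end{proof}

\section{Counting Lagrangian ideals}\label{lagproof}

\subsection{Preliminaries}

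We prove Theorem \ref{lag}. The functions $\Phi^C$ and $\Psi^C$ depend
only on the ideal $(f,g)$. The functions $\Phi^D$ and $\Psi^D$ are
unchanged by $g\mapsto g+pf$, by $f\mapsto f+pyg$ (for $p\in\oo[y]$),
and by multiplication of $f$ or $g$ by an element of $\oo^\times$. By
Nakayama's lemma, all four are locally constant on pairs of bounded
degree in which one entry is monic of fixed degree. We may therefore
assume that the monic entry is separable and does not vanish at $0$.

We shall fix the monic entry and regard $\Phi$ and $\Psi$ as functions
of the other entry, extended by zero to nonintegral arguments. They
have compact support, and they are bounded by a polynomial in the
length of the finite ring in question. This justifies the integrations
below.

We use the following facts about the Weil index $\gamma(\mathsf q)$ of
a quadratic form \cite{We}. It is multiplicative in orthogonal sums,
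and it is $1$ if there is a self-dual lattice. We have
$\gamma(az^2)=\chi(a)^{v(a)}\gamma_{v(a)}$, and
\begin{equation}\label{index}
\gamma\bigl(\lambda(b\Nm w)\bigr)=\eta(b)\gamma_A.
\end{equation}
To check the constant in (\ref{index}), write
$\lambda(\Nm w)=\lambda(w_1^2)-\lambda(yw_2^2)$. The first term has a
self-dual lattice. The index of the second is the phase of its Gauss
sum on $y^{-1}R/R$, which is $\sum_{z\in\oo/f(0)}\psi(z^2/f(0))$.

Let $\Lambda$ be self-dual for a bilinear form. Let $\beta$ be an
invertible operator such that $\langle w,\beta w'\rangle$ is symmetric,
and put $\mathsf q_\beta(w)=\langle w,\beta w\rangle$. Weil's formula
for the Fourier transform of $\psi\circ\mathsf q_\beta$ gives
\begin{equation}\label{weil}
\int_\Lambda\psi(\mathsf q_\beta(w))\,dw
=\gamma(\mathsf q_\beta)\,|\det\beta|^{-1/2}
\int_\Lambda\psi(\pm\mathsf q_{\beta^{-1}}(w))\,dw.
\end{equation}
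The sign is $+$ if the bilinear form is alternating and $-$ if it is
symmetric.

Fix $f$ monic, and regard $\Phi^C(f,g)$ or $\Phi^D(f,g)$ as a function
$\Phi(g)$ of $g\in A^\times$. By Lemma \ref{dictionary},
\begin{equation}\label{count}
\Phi(c\Nm w)=\#\{\Lambda\in\cX_c:w\in\Lambda\}.
\end{equation}
Hence the contribution of the coset $c\Nm\tA^\times$ to the Fourier
transform $\hat\Phi(b)=\int_A\Phi(g)\psi(\lambda(bg))\,dg$ is
\begin{equation}\label{unfold}
\sum_{\Lambda\in T\backslash\cX_c}\vol(T_\Lambda)^{-1}
\int_\Lambda\psi\bigl(\lambda(bc\Nm w)\bigr)\,dw,
\end{equation}
for a suitable Haar measure $dw$.

\subsection{The symplectic case}\label{symplectic}

We claim that both $\Phi=\Phi^C$ and $\Psi=\Psi^C$ satisfy
\begin{equation}\label{feC}
\widehat{\eta\Phi}(b)=\gamma_A\,\eta(b)\,|yb^2|^{-1/2}\,
\hat\Phi\bigl(1/(yb)\bigr).
\end{equation}
For $\Phi$, apply (\ref{weil}) with $\beta=bx$ to each term of
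(\ref{unfold}). The Weil index is $\eta(bc)\gamma_A$. Multiply by
$\eta(c)$ and sum over $c$.

For $\Psi$, (\ref{weights}) gives
$\Psi(g)=q^{d/2}\sum_L\rho_L(1)1_{L^\vee}(g)$. Therefore
$$\hat\Psi(b)=q^{d/2}\sum_{L\ni b}\vol(L^\vee)\rho_L(1).$$
Replacing $L$ by $g^{-1}L$ and using (\ref{equiv}), we also have
$\eta(g)\Psi(g)=q^{d/2}\sum_{L\subset R}\rho_L(g)$. By (\ref{rhohat}),
$$\widehat{\eta\Psi}(b)=\eps^d\gamma_A\sum_{L\ni1}\vol(L^\vee)\rho_L(yb).$$
Replace $L$ by $ybL$ in this sum. Since $\eta(y)=\eps^d$, we obtain
(\ref{feC}).

We now argue by induction on the degree $n$ of the monic entry $f$. For
$n=0$ both sides are $1$. Let $n\ge1$, and call $(f,g)$ \emph{bad} if
$\deg g<n$ and $\Phi^C(f,g)\ne\Psi^C(f,g)$. The bad pairs form an open
set. Suppose that it is not empty, and let $r$ be the least valuation
of the coefficient $g_{n-1}$ on it. If $g_{n-1}$ is a unit, we may
exchange $f$ and $g$ and apply the induction hypothesis. So $r\ge1$.

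Take a bad pair with $f$ separable and $f(0)\ne0$, and put
$\Delta=\Phi-\Psi$. This function is supported where
$\lambda(g)\in\varpi^r\oo$. So $\hat\Delta$ and $\widehat{\eta\Delta}$
are invariant under $b\mapsto b+\varpi^{-r}$. Write $A=A'\times A''$
with $A'$ a field, and put
$$H(b')=\int_{A''}\Bigl(|\hat\Delta(b',b'')|^2
+|\widehat{\eta\Delta}(b',b'')|^2\Bigr)\,db''.$$
This is bounded, by the Plancherel formula on $A''$ and the
Cauchy-Schwarz inequality on $A'$. It has period $\varpi^{-r}$. By
(\ref{feC}), it satisfies $H(b')=|y'b'^2|^{-1}H(1/(y'b'))$, where $y'$
is the image of $y$ in $A'$. Since $\Delta\ne0$, Lemma
\ref{uncertainty} shows that $y'/\varpi^{2r}$ is integral.

This holds for every field factor $A'$, so $v(f_{n-1})\ge2r$. By
density, the same inequality holds for every bad pair. But if $(f,g)$
is bad, then so is $(f+g,g)$. Hence $v(g_{n-1})\ge2r$ for every bad
pair, which contradicts the choice of $r\ge1$. This proves that
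$\Phi^C=\Psi^C$.

\subsection{The even orthogonal case}

Let $(\mathrm E_n)$ be the assertion that $\Phi^D=\Psi^D$ when the
first entry is monic of degree $n$. Let $(\mathrm O_n)$ be the same
assertion for the second entry. In $(\mathrm E_0)$ both sides are $1$.
We show here that $(\mathrm O_{n-1})$ implies $(\mathrm E_n)$, and in
the next subsection that $(\mathrm E_n)$ implies $(\mathrm O_n)$.

Fix $f$ monic of degree $n\ge1$. If $d$ is odd, then $V_c$ has no
self-dual lattice and both sides vanish. Let $d$ be even. We claim that
both $\Phi$ and $\Psi$ satisfy
\begin{equation}\label{feD}
\hat\Phi(b)=\eta(b)\,|b|^{-1}\hat\Phi(1/b).
\end{equation}
For $\Phi$, apply (\ref{weil}) with $\beta=b$ to (\ref{unfold}). The
Weil index is $\eta(b)$ whenever $\cX_c$ is not empty, and
$\Phi(-g)=\Phi(g)$. For $\Psi$, (\ref{weights}) and Lemma
\ref{lattices}(b) give
$$\hat\Psi(b)=\sum_{L\ni1,b}\vol(L^\vee)\theta(C_L).$$
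Now replace $L$ by $bL$.

By $(\mathrm O_{n-1})$, the difference $\Delta=\Phi-\Psi$ is supported
where $\lambda(g)\in\varpi\oo$. As before, Lemma \ref{uncertainty}
applies to $H(b')=\int_{A''}|\hat\Delta|^2$, now with $a=1$ and
$\beta=\varpi^{-1}$. So $\Delta=0$.

\subsection{The odd orthogonal case}

Fix $f$ monic of degree $n\ge0$. We compare $\Phi^D(h,f)$ with
$\Psi^D(h,f)$, and we may assume that $\deg h\le n$. Use the
coordinates
$$a=h/y\in A,\qquad\zeta=h(0)/f(0)\in F.$$
The coefficient of $y^n$ in $h$ is $\lambda(a)+\zeta$. For $\nu$ modulo
$2$ put
$$\hat\Phi_\nu(b,\beta)=\iint\Phi(a,\zeta)\,\chi(\zeta)^\nu|\zeta|^{-1/2}
\psi\bigl(\lambda(ab)+\beta\zeta\bigr)\,da\,d\zeta,$$
and define $\hat\Psi_\nu$ in the same way. We claim that, for
$e=v(\beta)\ge0$, both satisfy
\begin{equation}\label{feB}
\hat\Phi_\nu(b,\beta)=\eps^{\nu+e}\,\frac{\gamma_{d+e}}{\gamma_d}\,
\chi(\beta)^{d+e}\,\eta(b)\,|b|^{-1}|\beta|^{-1/2}\,
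\hat\Phi_{\nu+e}(1/b,1/\beta).
\end{equation}

Consider first $\Phi$. For $P=xf(x^2)$ and $Q=h(x^2)$, the quadratic
form on $\tA\times F$ is $\lambda(a\Nm w)+\zeta z^2$. It has no
self-dual lattice unless $v(\zeta)\equiv d$. Restrict the integral to
$a\in a_0\Nm\tA^\times$ and $\zeta\in\zeta_0F^{\times2}$. As in
(\ref{unfold}), it becomes a fixed linear combination of the integrals
$$\int_\Lambda\psi\bigl(\lambda(ba_0\Nm w)+\beta\zeta_0z^2\bigr)\,dw\,dz,$$
over lattices $\Lambda$ that are self-dual for $(a_0,\zeta_0)$. The Weil
index is $1$ at $(b,\beta)=(1,1)$. In general it is therefore
$$\eta(b)\,\frac{\gamma(\beta\zeta_0z^2)}{\gamma(\zeta_0z^2)}
=\eta(b)\,\chi(\beta)^{d+e}\chi(\zeta_0)^e\,\frac{\gamma_{d+e}}{\gamma_d}.$$
Apply (\ref{weil}) and sum over $a_0$ and $\zeta_0$. Since $\Phi$ is
invariant under $h\mapsto-h$, we have
$\hat\Phi_{\nu+e}(-b,-\beta)=\eps^{\nu+e}\hat\Phi_{\nu+e}(b,\beta)$.
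This gives (\ref{feB}).

Now consider $\Psi$. Let $I\ni f$ and $L=I/(f)$. In our coordinates,
$$E=I/yI=\{(a,\zeta)\in(y^{-1}L/L)\times F:\lambda(a)+\zeta\in\oo\}.$$
The element $f$ is $(0,1)$, and $E/f=C_L$. Orient $E_M=E/\varpi^Mf$ by
$[f]\cdot o_L$. This module is also an extension of
$\varpi^j\oo/\varpi^{M+d}\oo$ by $K$. Let $h\in E$ satisfy
$v(\zeta)\le M-d$, with $v(h(0))$ even. Apply Lemma \ref{generator} once
to $f$ and once to $h$, and use Lemma \ref{lattices}(c). We find that
$o_K\cdot[\varpi^j]$ equals both
$$\eps^{(M+d)j}\chi(f(0))^M\,[f]\cdot o_L\quad\text{and}\quad
\eps^{(M+d)j}\chi(h(0))^{M+d}\,[h]\cdot o_{E/h}.$$
Since $h$ has length $M-v(\zeta)$ in $E_M$, it follows that
$$\chi(\zeta)^{M+d}|\zeta|^{-1/2}\sym I_h
=\chi(f(0))^d\,q^{M/2}\rho_{E_M}(h).$$
If $v(h(0))$ is odd, both sides vanish. On the excluded region
$v(\zeta)>M-d$, each side has integral $O(q^{-M/2})$.

Let $M\to\infty$ with $M+d\equiv\nu$. The contribution of $I$ to
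$\hat\Psi_\nu(b,\beta)$ vanishes unless $b\in L^\vee$. In that case it
is the limit of
$$\chi(f(0))^d\vol(L)\,q^{-M/2}\sum_{h\in E_M}\rho_{E_M}(h)\,
\psi\bigl(\lambda(ab)+\beta\zeta\bigr).$$
The dual of $E_M$ is $(C_{L^\vee}\times\varpi^{-M}\oo)/(1,1)$. By Lemma
\ref{lattices}(b), its orientation is
$\chi(-f(0))^d\,o_{L^\vee}\cdot[\varpi^{-M}]$. Apply Lemma
\ref{selfdual} and rename $L^\vee$ as $L$. This gives
$$\hat\Psi_\nu(b,\beta)=\eps^dq^{d/2}\gamma_\nu\sum_{L\ni1,b}
\vol(L^\vee)\lim_M\rho_M\bigl((1,1),(b,\beta)\bigr),$$
where $\rho_M$ is formed with $C=C_L$. Apply Lemma \ref{exchange}, and
then replace $L$ by $bL$. We obtain (\ref{feB}), with the constant
$\eps^{de+\nu(e+1)}\gamma_\nu/\gamma_{\nu+e}$ in place of
$\eps^{\nu+e}\gamma_{d+e}/\gamma_d$. The two constants agree: both are
$\eps^\nu$ for even $e$, and both are $\eps^{\nu+d+1}\gamma$ for odd
$e$.

By $(\mathrm E_n)$, the difference $\Delta=\Phi-\Psi$ is supported where
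$\lambda(a)+\zeta\in\varpi\oo$. So the function
$$H(\beta)=\int_A\bigl(|\hat\Delta_0(b,\beta)|^2
+|\hat\Delta_1(b,\beta)|^2\bigr)\,db$$
has period $\varpi^{-1}$. It is bounded, as in Section
\ref{symplectic}. By (\ref{feB}), it satisfies
$H(\beta)=|\beta|^{-1}H(1/\beta)$ for $0<|\beta|\le1$, and hence for all
$\beta\ne0$. Lemma \ref{uncertainty} gives $H=0$, so $\Delta=0$. This
completes the proof of Theorem \ref{lag}. \qed

\section{Proof of the Main Theorem}\label{proof}

Multiplicative Haar measures on \'etale algebras give volume $1$ to the
units of the maximal order. With our measure on $T$, the measure on
$\tA^\times$ then decomposes along $\Nm$ as the product of those on $T$
and $A^\times$. We write $[L]$ for the class of a lattice modulo
$A^\times$, and $m_L$ for the inverse volume of its stabilizer.

\subsection{The functional equation}

For a Schwartz function $\varphi$ on $A$, put
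$Z(\varphi,s)=\int\varphi(t)\eta(t)|t|^s\,d^\times t$. By (\ref{equiv})
and (\ref{weights}),
\begin{align*}
\cL^C_f(s)&=q^{d/2}\sum_{[L]}m_L\vol(L)^{-s}Z(\rho_L,s),\\
\cL^D_f(s)&=\sum_{[L]}m_L\vol(L)^{-s}\theta(C_L)Z(1_L,s).
\end{align*}
These sums are finite. By Tate's theory \cite{Ta},
$Z(\varphi,s)/L(s,\eta)$ is a Laurent polynomial in $q^{-s}$. Each
$\cP_f$ is also a power series over $\mathbb Z$ with constant term $1$,
so it is a polynomial.

Tate's functional equation for the character $\psi\circ\lambda$ reads
$$\frac{Z(\hat\varphi,1-s)}{L(1-s,\eta)}
=\gamma_A\,q^{(a(\eta)-2\ell(\oo_A/R))(1/2-s)}\,
\frac{Z(\varphi,s)}{L(s,\eta)}.$$
Here we have used that the root number of a quadratic character is the
Weil index of the norm form \cite[\S1]{JL}, and that $\oo_A^\vee$ has
colength $2\ell(\oo_A/R)$ in $\oo_A$. By (\ref{rhohat}),
$$Z(\hat\rho_L,1-s)=\gamma_A\,q^{d(1/2-s)}\vol(L)\,Z(\rho_{L^\vee},1-s).$$
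In type $D$ we have instead $\hat1_L=\vol(L)1_{L^\vee}$,
$\theta(C_L)=\theta(C_{L^\vee})$ and $\gamma_A=1$. Summing over $[L]$
gives $\cP_f(q^{-s})=q^{\delta(1-2s)}\cP_f(q^{s-1})$ in both cases. This
proves (1).

\subsection{A common form for the three types}

Define Schwartz functions $\phi_L(u,u^*)$ on $A\times A$, supported on
$L\times L^\vee$, as follows. With $K=K_L(u^*)$, put
$$\phi_L(u,u^*)=
\begin{cases}
\theta(C_L)&\text{in type }D,\\
|K|^{1/2}\theta(K)&\text{in type }C,\\
\bigl(\eps^d\chi(f(0))\bigr)^{\ell(K)}|K|^{1/2}\rho_K(u)
&\text{in type }B.
\end{cases}$$
In type $B$ the value is $0$ unless the class of $u$ lies in $K$. By
Lemma \ref{lattices}(a),
$\phi_{tL}(tu,t^{-1}u^*)=\eta(t)\phi_L(u,u^*)$. We claim that in all
three types, for $w\in\tA^\times$,
\begin{equation}\label{common}
\#\{\Lambda\in\cX_c:w\in\Lambda\}=\sum_L\phi_L(c\Nm w,1).
\end{equation}
In types $C$ and $D$ this is Theorem \ref{lag}, combined with
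(\ref{count}) and (\ref{weights}).

In type $B$, put $u=c\Nm w$. Let $h\in F[y]$ be the polynomial of degree
at most $n$ with $h\equiv u\pmod f$ and $h(0)=\varpi^{2M}$. By Lemma
\ref{dictionary}, $\Phi^D(h,f)$ counts the $\Lambda\in\cX_c$ that
contain $(w,\varpi^M)$. For large $M$, this is the left side of
(\ref{common}).

For large $M$, we have $h\in I$ exactly when $u\in L=I/(f)$ and the
class of $u$ lies in $K$. Write $I/yI=K\oplus\oo e$ with
$e(0)=\varpi^j$, so that $h=(u,\varpi^{2M-j}e)$. In $I/(yI+\oo h)$, the
element $e$ generates a long cyclic summand with quotient $K/u$, and
$\varpi^{2M-j}e=-u$. Thus (\ref{long}) gives
$$\sym I_h=\eps^j|K|^{1/2}\rho_K(u),$$
where $K$ is oriented by (\ref{oK}). By (\ref{twoK}), this equals
$\phi_L(u,1)$. So Theorem \ref{lag} gives (\ref{common}) in this case
too.

\subsection{Letting the vector tend to zero}

Regard (\ref{common}) as a function of $g=c\Nm w\in A^\times$. Integrate
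it against $\eta_2(g)|g|^s\,d^\times g$, divide by
$\zeta_{\tA}(s)=\zeta_A(s)L(s,\eta)$, and evaluate at $s=0$. We use the
following fact repeatedly: for a Schwartz function $\varphi$ on an
\'etale algebra $B$, the value of
$\zeta_B(s)^{-1}\int\varphi(t)|t|^s\,d^\times t$ at $s=0$ is
$\varphi(0)$.

The integral of the left side is
$$\sum_c\eta_2(c)|c|^s\sum_{\Lambda\in T\backslash\cX_c}
\vol(T_\Lambda)^{-1}\int_{\tA^\times}1_\Lambda(w)|w|^s\,d^\times w.$$
So the left side yields $\orb(f_1,f_2)$. The integral of the right side
is
$$\sum_{[L]}m_L\iint\phi_L(u,u^*)\,\eta_2(u)\,\eta_1(u^*)\,|uu^*|^s\,
d^\times u\,d^\times u^*.$$
Division by $\zeta_A(s)$ sets the $A_1$-component of $u$ and the
$A_2$-component of $u^*$ equal to zero. The remaining integrals become
entire after division by $L(s,\eta)$. We may therefore multiply each of
them by the $s$th power of a positive constant without changing the
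result.

As elements of $A$, we have $f_1\in A_2$ and $f_2\in A_1$. Substitute
$u=t^{-1}f_1$ and $u^*=tf_2$ with $t\in A^\times$, and use the
equivariance of $\phi_L$. With $R_i=\oo[y]/(f_i)$, we obtain
\begin{equation}\label{limit}
\orb(f_1,f_2)=\left.\frac{\eta_2(f_1)\eta_1(f_2)}{L(s,\eta)}
\sum_L\frac{\phi_L(f_1,f_2)}{[R_1:L_1]^{s}\,[L_2:f_1R_2]^{s}}
\right|_{s=0}.
\end{equation}
The restriction of $\lambda(f_2\,\cdot\,)$ to $A_1$ is the form
$\lambda$ of $A_1$. So the conditions $f_2\in L^\vee$ and $f_1\in L$ say
that $L_1$ is an ideal $I_1/(f_1)$ of $R_1$, and that $L_2=f_1M^\vee$
for an ideal $M=I_2/(f_2)$ of $R_2$. Here $M^\vee$ is the dual in $A_2$,
and $[L_2:f_1R_2]=[R_2:M]$.

\subsection{Descent}

Fix $L_1$ and $L_2$, and put $U=\Hom_\oo(L_1,L_2)$. The lattices $L$
with these two pieces are the graphs of the maps
$\varphi\in\Hom_\oo(L_1,A_2)/U$ such that $y\varphi-\varphi y\in U$. The
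operator $\varphi\mapsto y\varphi-\varphi y$ has determinant
$\pm\res(f_1,f_2)$. So there are $|\res(f_1,f_2)|^{-1}$ such lattices.
The class of $C_L$ in
$$\Ext^1(C_{L_1},C_{L_2})=U/(yU+Uy)$$
is the image of $y\varphi-\varphi y$. It is therefore uniformly
distributed.

The number $\phi_L(f_1,f_2)$ is a multiple of $\theta$ of a subquotient
of $C_L$. This subquotient is a uniformly random extension
\begin{itemize}
\item of $C_{L_1}$ by $C_{M^\vee}$, in type $D$;
\item of $K_{L_1}(1)$ by $C_{M^\vee}$, in type $C$;
\item of $K_{L_1}(1)$ by $C_{M^\vee}/1$, in type $B$.
\end{itemize}
By Lemma \ref{lattices}(a), (b) and (d), its orientation is the product
of those of the two pieces, up to a sign independent of $L$. By Lemma
\ref{average}, only pieces of even length contribute. In type $B$ we
then have $\ell(K_L(f_2))\equiv d_2$, so the extra sign in $\phi_L$ is
also constant.

Lemma \ref{average} and (\ref{weights}) now show that the average of
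$\phi_L(f_1,f_2)$ is a constant sign $\sigma$ times
$$\sym{I_1}_{f_1}\sym{I_2}_{f_2},\qquad
q^{d_2/2}\sym{I_1}\sym{I_2}_{f_2},\qquad
\sym{I_1}\sym{I_2},$$
in types $D$, $C$ and $B$ respectively. Insert this in (\ref{limit}) and
sum over $I_1$ and $I_2$. We obtain (3), up to the sign
$\sigma\,\eta_2(f_1)\eta_1(f_2)$. In particular, both sides of (3)
vanish in types $C$ and $D$ when $d_2$ is odd.

\subsection{The sign}

Assume that $d_2$ is even in types $C$ and $D$. The sign $\sigma$ only
compares orientations, so it can be read off at $L=R$, where $L_1=R_1$
and $M=R_2$. On $C_R=\oo/f(0)$ we have
$$[1]=\chi(f_1(0))^{d_2}\,[f_1]\cdot[1]=\chi(f_2(0))^{d_1}\,[f_2]\cdot[1].$$
This gives $\sigma=1$ in type $D$, where $d_1$ is even as well, and
$\sigma=\chi(f_2(0))^{d_1}$ in type $C$.

In type $B$, the element $f_1$ generates $K=K_R(f_2)$, which has length
$d_2$. It pairs with $1$ to give $-1/f_2(0)$. Hence
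$|K|^{1/2}\rho_K(f_1)=\chi(f_2(0))^{d_1}\chi(-f_2(0))^{d_2}$, and
$$\sigma=\phi_R(f_1,f_2)
=\eps^{d_1d_2}\chi(f_1(0))^{d_2}\chi(f_2(0))^{d_1}.$$
In all three types, then, $\sigma$ is the Hilbert symbol
$(f_1(0),f_2(0))$.

Finally, we use the reciprocity law for the projective line
\cite[Chapter 7]{GS}. It says that the norms to $K_2(F)$ of the residues
of an element of the Milnor group $K_3(F(y))$ sum to zero. Apply it to
$\{f_1,f_2,y\}$ and take Hilbert symbols, which are compatible with
norms. The roots of $f_1$ contribute $\eta_1(f_2)$, the roots of $f_2$
contribute $\eta_2(f_1)$, and the origin contributes $(f_1(0),f_2(0))$.
Infinity contributes a power of $(-1,-1)$, which is $1$ because $q$ is
odd. So $\sigma\,\eta_2(f_1)\eta_1(f_2)=1$.

This proves (3). Part (2) is the case $f_2=1$. \qed

\begin{thebibliography}{CKL}

\bibitem[Al]{Al} S. A. Altu\u g, Beyond Endoscopy via the trace formula:
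1, Compos. Math. 151 (2015).

\bibitem[ADK]{ADK} E. Arbarello, C. De Concini and V. Kac, The infinite
wedge representation and the reciprocity law for algebraic curves, Proc.
Sympos. Pure Math. 49 (1989).

\bibitem[A]{A} J. Arthur, A stratification related to characteristic
polynomials, Adv. Math. 327 (2018).

\bibitem[BP]{BP} R. Beuzart-Plessis, A new proof of the Jacquet-Rallis
fundamental lemma, Duke Math. J. 170 (2021).

\bibitem[CC]{CC} L. Cai and X. Cui, Orbital integrals on unitary groups
and zeta values, arXiv:2611.29994.

\bibitem[CKL]{CKL} S. Cho, T. Kang and Y. Lee, Stable orbital integrals
for classical Lie algebras and smooth integral models, arXiv:2411.16054.

\bibitem[CHL]{CHL} R. Cluckers, T. Hales and F. Loeser, Transfer
principle for the fundamental lemma, in \emph{On the stabilization of
the trace formula}, International Press, 2011.

\bibitem[CuH]{CuH} C. Cunningham and T. Hales, Good orbital integrals,
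Represent. Theory 8 (2004).

\bibitem[FLW]{FLW} A. Forey, F. Loeser and D. Wyss, A motivic
fundamental lemma, arXiv:2308.12195.

\bibitem[GS]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras
and Galois cohomology}, Cambridge University Press, 2006.

\bibitem[GH]{GH} J. Gordon and T. Hales, Virtual transfer factors,
Represent. Theory 7 (2003).

\bibitem[H]{H} T. Hales, Hyperelliptic curves and harmonic analysis,
Contemp. Math. 177 (1994).

\bibitem[JL]{JL} H. Jacquet and R. Langlands, \emph{Automorphic forms on
$GL(2)$}, Lecture Notes in Math. 114, 1970.

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, Fixed point varieties on
affine flag manifolds, with an appendix by J. Bernstein and D. Kazhdan,
Israel J. Math. 62 (1988).

\bibitem[KP]{KP} D. Kazhdan and S. Patterson, Towards a generalized
Shimura correspondence, Adv. Math. 60 (1986).

\bibitem[KV]{KV} D. Kazhdan and Y. Varshavsky, On endoscopic transfer of
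Deligne-Lusztig functions, Duke Math. J. 161 (2012).

\bibitem[KT]{KT} O. Kivinen and C.-C. Tsai, Shalika germs for tamely
ramified elements in $GL_n$, arXiv:2209.02509.

\bibitem[MW]{MW} Z. Mao and C. Wan, A relative trace formula for the
orthogonal Gan-Gross-Prasad model and the proof of its fundamental
lemma, arXiv:2611.12724.

\bibitem[N]{N} B. C. Ng\^o, Le lemme fondamental pour les alg\`ebres de
Lie, Publ. Math. IH\'ES 111 (2010).

\bibitem[St]{St} The Stacks Project, \emph{Chow homology and Chern
classes}, section on determinants of finite length modules.

\bibitem[Ta]{Ta} J. Tate, Fourier analysis in number fields and Hecke's
zeta-functions, in \emph{Algebraic number theory}, Academic Press, 1967.

\bibitem[T]{T} C.-C. Tsai, Inductive structure of Shalika germs and
affine Springer fibers, arXiv:1512.00445.

\bibitem[W1]{W1} J.-L. Waldspurger, \emph{Int\'egrales orbitales
nilpotentes et endoscopie pour les groupes classiques non ramifi\'es},
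Ast\'erisque 269 (2001).

\bibitem[W2]{W2} J.-L. Waldspurger, Endoscopie et changement de
caract\'eristique, J. Inst. Math. Jussieu 5 (2006).

\bibitem[We]{We} A. Weil, Sur certains groupes d'op\'erateurs unitaires,
Acta Math. 111 (1964).

\bibitem[X]{X} J. Xiao, Endoscopic transfer for unitary Lie algebras,
arXiv:1802.07624.

\bibitem[Y1]{Y1} Z. Yun, The fundamental lemma of Jacquet and Rallis,
with an appendix by J. Gordon, Duke Math. J. 156 (2011).

\bibitem[Y2]{Y2} Z. Yun, Orbital integrals and Dedekind zeta functions,
arXiv:1303.2420.

\bibitem[Z]{Z} D. Zagier, Modular forms whose Fourier coefficients
involve zeta-functions of quadratic fields, Lecture Notes in Math. 627
(1977).

\end{thebibliography}

\end{document}
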